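\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\A}{{\mathbb A}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\W}{{\mathcal W}}
\newcommand{\V}{{\mathcal V}}
\newcommand{\Sh}{{\mathcal S}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\bV}{{\mathbf V}}
\newcommand{\bH}{{\mathbf H}}
\newcommand{\bG}{{\mathbf G}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\Kn}{{\mathsf K}}
\newcommand{\tw}{{}^{\tau}\!}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Km}{Km}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\vol}{vol}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
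\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title[Zero-cycles on products of elliptic curves]{Products of elliptic curves, Lagrangian cycles on moduli of shtukas, and the Bloch--Beilinson conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Bloch--Beilinson conjecture predicts that, over a global field, a zero-cycle is determined up to torsion by its degree and its image in the Albanese variety. We prove this for the product of two elliptic curves over $\F_q(t)$, with $q$ odd, whenever the curves have multiplicative reduction at a common place. In particular it holds for the square of every non-isotrivial elliptic curve over $\F_q(t)$, and for the associated Kummer surfaces. No assumption is made on the conductors or the ranks.
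\end{abstract}

\maketitle

\section{Introduction}

By Abel's theorem, a divisor of degree $0$ on a curve is principal when its image in the Jacobian vanishes. For a smooth projective variety $Y$, the failure of the analogous statement is measured by the \emph{Albanese kernel} $T(Y)$. This is the group of zero-cycles of degree $0$ with trivial Albanese image, modulo rational equivalence. Mumford \cite{mumford} showed that $T(Y)$ is enormous for a complex surface with $p_g>0$. The opposite is expected over a global field \cite{bloch,beilinson}.

\begin{conj}[Bloch, Beilinson]\label{conj:bb}
If $Y$ is a smooth projective variety over a global field, then $T(Y)$ is a torsion group.
\end{conj}

The first case to consider is a product of two elliptic curves. We prove the following.

\begin{thm}\label{thm:main}
Let $q$ be odd, and let $E,E'$ be elliptic curves over $K=\F_q(t)$. Suppose that there is a place of $K$ at which both have multiplicative reduction. Then $T(E\times E')$ is torsion. Equivalently, every zero-cycle of degree $0$ on the K3 surface $\Km(E\times E')$ is torsion.
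\end{thm}

\begin{cor}\label{cor:square}
For $p$ odd, Conjecture~\ref{conj:bb} holds for $E\times E$ and $\Km(E\times E)$, where $E$ is any non-isotrivial elliptic curve over $\F_{p^r}(t)$ or $\overline\F_p(t)$.
\end{cor}

Let us compare this with earlier work. A surface over $K$ is the generic fibre of a threefold over $\F_q$. Soul\'e \cite{soule} observed that Frobenius acts on cycles by a power of $q$. A Chow group is therefore torsion if Frobenius satisfies, \emph{modulo rational equivalence}, a polynomial not vanishing at that power. Such a polynomial is available when the threefold is dominated by a product of curves, and more generally when its motive is finite-dimensional \cite{kahn03}. This covers isotrivial $E,E'$; see \cite{kahn21} for the conjecture over function fields and its known cases. To our knowledge, the published cases with $p_g>0$ all depend on a special structure of this kind. Over number fields, Gazaki and Love \cite{gl} show for many pairs of elliptic curves that the cycles built from rational points are torsion.

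Our method uses geometric modularity: by Drinfeld's theorem, $E\times E'$ is dominated by a moduli space $Y$ of pairs of Drinfeld modules. We map $Y\times Y$ to the moduli stack $\Sh$ of orthogonal shtukas of rank $8$ on $\P^1$. The stack $\Sh$ has no level structure, and its Chow group in codimension $3$ has an explicit set of generators. It also carries cycles defined by Lagrangian subbundles, which pull back to combinations of Hecke and Frobenius correspondences. A class of infinite order in $T(E\times E')$ would give the generating series of these cycles more poles than the Chow group of $\Sh$ allows.

\begin{remark}
Several ingredients are borrowed. The map $Y\times Y\to\Sh$ is a geometric form of the doubling method of Piatetski-Shapiro and Rallis \cite{gpsr}. The Lagrangian cycles are analogues of Drinfeld's horocycles \cite{drinfeld87}, and generating series of cycles on shtukas are studied in \cite{yz,fyz}. Deriving rational equivalences from a parameter space with small Chow groups follows Voisin \cite{voisin}. Our treatment of the strata of $\Sh$ is similar to Brokemper's treatment of $G$-zips \cite{brokemper}.
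\end{remark}

\begin{remark}
We do not prove Conjecture~\ref{conj:bb} for all products of elliptic curves. The argument uses both the rationality of $K$ and the common multiplicative place, although Section~\ref{sec:examples} reaches some fields of higher genus. Nor do we prove that $T(E\times E')$ is finite.
\end{remark}

\section{General approach to constructing rational equivalences}\label{sec:general}

\begin{notation}
Let $k=\F_q$ with $q$ odd. From now on Chow groups have rational coefficients. For a $k$-scheme $S$ we write $\tw(\cdot)$ for pullback by $\mathrm{id}\times\mathrm{Frob}_q$ on $\P^1\times S$. An \emph{orthogonal bundle} is a vector bundle with a nondegenerate $\OO$-valued quadratic form and an orientation.
\end{notation}

\subsection{Orthogonal shtukas}
Let $\W$ be an orthogonal bundle on $\P^1\times S$, let $x\in\A^1(S)$, and let $\ell\subset\W|_x$ be an isotropic line. Locally choose a hyperbolic pair $e,f$ with $e$ lifting a generator of $\ell$, and replace it by $(t-x)^{-1}e,\ (t-x)f$. The resulting orthogonal bundle is the \emph{modification} of $\W$ along $\ell$. In rank $8$ the modifications at $x$ form a smooth quadric of dimension $6$.

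\begin{defn}
Let $\Sh$ be the stack of $x,y\in\A^1$ (the \emph{legs}) together with orthogonal bundles of rank $8$ and modifications
\[
\W_0\overset{x}{\dashrightarrow}\W_1\overset{y}{\dashrightarrow}\W_2\cong\tw\W_0 .
\]
Let $h_1,h_2\in\CH^1(\Sh)$ be the classes of the two isotropic lines, and let $I$ be the ideal they generate.
\end{defn}

We recall the standard smoothness principle for shtukas (see \cite[I.2]{lafforgue}, \cite{varshavsky}). Suppose that $(p_0,p_1)$ is a correspondence on a smooth stack, with $p_1$ smooth and representable of relative dimension $d$. Then its intersection with the graph $p_1\cong\mathrm{Frob}\circ p_0$ is a smooth Deligne--Mumford stack of dimension $d$, whose tangent spaces are those of the fibres of $p_1$. Thus $\Sh$ is smooth of dimension $14$ and locally of finite type.

We use four operations on $\Sh$.
\begin{enumerate}
\item The involution $\iota$ reverses the orientations.
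\item The partial Frobenius $\partial$ takes a shtuka to $\W_1\dashrightarrow\tw\W_0\dashrightarrow\tw\W_1$. Its square is Frobenius, so it is a finite flat universal homeomorphism. It preserves $I$.
\item Where $x\ne y$, the involution $\sigma$ performs the two modifications in the opposite order.
\item At a closed point $v$ of $\P^1$ avoided by the legs, the $\tau$-invariant formal sections form an \'etale local system of self-dual $\OO_v$-lattices, the \emph{Tate module}. Replacing it by another self-dual lattice in the same $K_v$-space gives an \emph{isogenous} shtuka. This defines finite \'etale correspondences preserving $I$. We write $\Kn$ for the one given by all neighbouring lattices at $v=\infty$.
\end{enumerate}

\subsection{Lagrangian cycles}
Let $\Lambda\subset\W$ be a Lagrangian subbundle. We say that the modification along $\ell$ \emph{raises} $\Lambda$ if $\ell\subset\Lambda|_x$, and \emph{lowers} it if $\ell$ is nowhere contained in $\Lambda|_x$. In these cases $\Lambda$ induces a Lagrangian subbundle of the modification, of degree $\deg\Lambda+1$ or $\deg\Lambda-1$ respectively. The inverse of a raising modification is lowering, and conversely.

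\begin{defn}
Let $\cA_n$ classify shtukas with a Lagrangian $\Lambda_0\subset\W_0$ of degree $n$ which is raised to $\Lambda_1$ and then lowered to $\Lambda_2=\tw\Lambda_0$. Define $\cB_n$ in the same way, lowering first and raising second.
\end{defn}

These stacks are smooth of dimension $2+3+6=11$. They are representable, separated, unramified and of finite type over $\Sh$. Let $\bar\cA_n,\bar\cB_n$ be the normalizations of $\Sh$ in them, which are finite over $\Sh$. The pushforwards of their fundamental classes are $\iota$-invariant cycles $A_n,B_n$ of codimension $3$. On an open substack of finite type these cycles vanish for $n\gg0$.

\begin{lemma}\label{lem:relations}
The involution $\sigma$ exchanges $A_n$ and $B_n$. With $\nu=|\P^3(k)|$, we have
\[
\partial^*B_{n+1}=A_n,\qquad \partial^*A_n=q^3B_{n+1},\qquad \Kn A_n=\nu(A_{n-1}+q^3A_{n+1}),
\]
and the last formula also holds for $B_n$.
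\end{lemma}

\begin{proof}
The statement about $\sigma$ is clear. The pullback of $\cB_{n+1}$ by $\partial$ classifies Lagrangians $\Lambda_1$ that are lowered to $\Lambda_2$ and then raised to $\tw\Lambda_1$. Lowering is an open condition, so it is unaffected by $\tau$. Hence $\W_1\dashrightarrow\W_0$ lowers $\Lambda_1$ to a Lagrangian $\Lambda_0$ with $\tw\Lambda_0=\Lambda_2$. The pullback is therefore $\cA_n$, which gives the first formula. The second follows because Frobenius acts by $q^3$ in codimension $3$. Finally, of the $\nu(1+q^3)$ neighbours at $\infty$, exactly $\nu$ raise a given Lagrangian.
\end{proof}

By normality, the Tate module of $\Lambda_0$ at any closed point $v$ avoided by the legs extends over $\bar\cA_n$ and $\bar\cB_n$ as a direct summand of the Tate module of $\W_0$. Consequently the limit of $\Lambda_0$ along a trait does not depend on the trait. Each geometric point of these stacks thus determines a $\tau$-stable Lagrangian $\Lambda$ in the generic fibre of $\W_0$, and the Tate module of $\Lambda$ is locally constant.

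For a map $f\colon Y\to\Sh$ from a smooth variety, the refined pullback \cite{fulton} writes $f^*A_n$ as a sum of \emph{contributions} from the connected components of $Y\times_\Sh\bar\cA_n$. The same applies to $B_n$.

\begin{lemma}\label{lem:limit}
\begin{enumerate}
\item[(a)] The contribution of a Lagrangian does not change when $f$ is replaced by an isogenous family, although its index $n$ may change.
\item[(b)] At a point of $\bar\cA_n$ or $\bar\cB_n$ where $x=y$ is transcendental over $k$, the subbundle of $\W_0$ defined by $\Lambda$ has degree $n$. In the case of $\bar\cA_n$, the first modification raises it.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), the two \'etale projections of an isogeny correspondence pull back $\coprod_n\cA_n$ to the same stack, and normalization commutes with \'etale base change. The same holds for $\coprod_n\cB_n$.

For (b), extend $\Lambda_0$ flatly along a trait through the point. The limit is a subsheaf of degree $n$. Let $D$ be the divisor by which its determinant differs from that of its saturation. Since $x=y$, the effects of the two modifications on each of these determinants cancel, so $\tw D=D$. Thus $D$ is supported at points algebraic over $k$. The legs avoid these points, and the extension of the Tate module shows that the limit is a subbundle there. So $D=0$. The condition $\ell\subset\Lambda_0|_x$ is closed and therefore passes to the limit.
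\end{proof}

\subsection{Generators in codimension three}
Over an algebraically closed field, an orthogonal bundle of rank $8$ on $\P^1$ is $\bigoplus_{i=1}^4(\OO(\lambda_i)\oplus\OO(-\lambda_i))$. We call the multiset of the $\lambda_i\ge0$ its \emph{type}, and we omit zero entries when writing it. The types of $\W_0$ and $\W_1$ stratify $\Sh$.

\begin{prop}\label{prop:generators}
Let $\mathcal U\subset\Sh$ be an open union of finitely many strata. Modulo $I$, the $\iota$-invariant part of $\CH^3(\mathcal U)$ is spanned by the $A_n$ with $n\ge3$ and the $B_n$ with $n\ge4$.
\end{prop}

\begin{proof}
\emph{The strata.} Up to an automorphism of the bundle, an isotropic line at $x$ is the fibre of a summand $\OO(a)$, where $a\in\Z$ is its position in the Harder--Narasimhan filtration. The modification replaces $\OO(\pm a)$ by $\OO(\pm(a+1))$. If there are $N$ summands of degree at least $a$, the lines of position $a$ form a variety of dimension $N-1$ when $a>0$, and $N-2$ when $a\le0$.

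On a stratum, therefore, one type $\mu$ is changed into the other by increasing an entry $a\ge0$ to $a+1$. Using $\partial$, we may assume that $\mu$ is the type of $\W_0$. Let $r_j$ be the number of its four entries equal to $j$. The first line has position $a$ and the second has position $-a-1$. Adding the two dimensions, we find that the stratum has codimension
\[
7-r_a-r_{a+1}\quad(a\ge1),\qquad\qquad r_1+2\sum_{j\ge2}r_j\quad(a=0).
\]
The strata of codimension at most $3$ are as follows, where $m\ge2$.
\begin{center}
\begin{tabular}{|c|l|}\hline
codimension & strata\\ \hline
$0$ & $a=0$, $\mu$ trivial\\ \hline
$1$ & $a=0$, $\mu=(1)$\\ \hline
$2$ & $a=0$, $\mu=(1,1)$ or $(m)$\\ \hline
$3$ & $a=0$, $\mu=(m,1)$\\ \hline
$3$ & $a=0$, $\mu=(1,1,1)$; or $a\ge1$, all four entries in $\{a,a+1\}$\\ \hline
\end{tabular}
\end{center}
Call the strata of the last row \emph{balanced}.

A point of a stratum consists of $\W_0$, lines of position $a$ in $\W_0|_x$ and in $\tw\W_0|_y$, and an isomorphism between the two resulting modifications. These isomorphisms form a torsor under a connected linear group. In particular, each balanced stratum has two components, which are exchanged by $\iota$, and the other strata in the table are irreducible.

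\emph{Strata of codimension $c\le2$.} We claim that on such a stratum every invariant class of codimension $3-c$ lies in $I$. The graded pieces of $\W_0$ are $M\boxtimes\OO(b)$, $M_0\boxtimes\OO$ and $M^\vee\boxtimes\OO(-b)$, where $b\ge1$ and $M$ has rank $r\le c$.

A connected linear group has no rational Chow groups in positive codimension. By localization, all classes on the stratum are therefore pulled back from the stack of $\W_0$ with its two lines. Up to affine bundles and unipotent groups, that stack is a product of two quadric bundles of dimension $6-2r$ over $B(\mathrm{GL}_r\times\SO_{8-2r})$. Its Chow ring is generated by:
\begin{itemize}
\item $h_1,h_2$, the Chern classes of $M$, and the Pontryagin classes of $M_0$;
\item the Euler class of $M_0$ and the difference of the two rulings on each quadric.
\end{itemize}
The classes of the second kind are anti-invariant under $\iota$ and have degree at least $3-r$. Since $2(3-r)>3-c$, they do not occur in the invariant classes in question.

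It remains to show that $c_1(M)$ and $\mathrm{ch}_2(M_0)$ lie in $I$. Put $\delta=c_1(R\Gamma(\P^1,\W_0(-1)))=2b\,c_1(M)$. Each modification changes this class by a multiple of $h_i$, while $\tau$ multiplies it by $q$. Hence $(q-1)\delta\in I$. Next, $\W_0|_\infty$ is isomorphic to its Frobenius pullback. Its second Chern character $2\,\mathrm{ch}_2(M)+\mathrm{ch}_2(M_0)$ therefore vanishes. This proves the claim.

\emph{The strata $\mu=(m,1)$.} Consider the closed locus where both types have an entry at least $m$. Let $\Sh_m$ be its open subset where both have one entry equal to $m$ and all others at most $1$. With its reduced structure, $\Sh_m$ is open in the stack of shtukas with a $\tau$-stable isotropic line subbundle $N$ of degree $m$ that is unchanged by the modifications. Here each line $\ell$ lies in $N^\perp\setminus N$, so $\Sh_m$ is smooth of dimension $2+5+5=12$.

On $\Sh_m$ the quotients $N^\perp/N$ form a shtuka of rank $6$. On each component, one of its two bundles is generically trivial. The determinant of cohomology of the twist of this bundle by $\OO(-1)$ defines a divisor supported exactly where the bundle is nontrivial. This divisor is a positive multiple of the closure of the stratum $\mu=(m,1)$ in that component. Its class lies in $I$, by the argument used for $\delta$. Together with the claim, this shows that all invariant divisor classes on $\Sh_m$ lie in $I$.

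We now apply localization, treating each $\Sh_m$ as a single stratum. It shows that the closures of the balanced strata span the invariant classes modulo $I$.

\emph{The balanced strata.} Let $n\ge3$ be the sum of the entries of $\mu$. The positive part of $\W_1$ is a Lagrangian $\Lambda_1$ of degree $n+1$. Its transform in $\W_0$ is the only Lagrangian of degree $n$ in its family, and the same holds in $\tw\W_0$. So the stratum lifts to $\cA_n$, and it does so uniquely.

Conversely, $(\Lambda_0\subset\Lambda_1\supset\tw\Lambda_0)$ defines a smooth map from $\cA_n$ to the $8$-dimensional stack of shtukas of rank $4$. The strata of that stack have dimension $4+r_a+r_{a+1}$ by the same count as above, where $r_j$ now counts the summands $\OO(j)$ of $\Lambda_0$. Thus at each generic point of $\cA_n$, all summands of $\Lambda_0$ and $\Lambda_1$ have degree $a$ or $a+1$. For $n\ge3$ this puts the point in the balanced stratum. Hence $A_n$ is the class of the closure of that stratum. Applying $\partial$ gives $B_{n+1}$.
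\end{proof}

\subsection{Counting poles}
\begin{defn}
Let $\cE$ be the space of pairs of Laurent series
\[
\Bigl(\sum_n\theta(A_n)u^{-n},\ \sum_n\theta(B_n)u^{-n}\Bigr)\in\Q((u))^2,
\]
where $\theta$ is a linear form on $\CH^3(\mathcal U)$ vanishing on $I$, for some $\mathcal U$ as above. Let $\cE_0\subset\cE$ consist of the pairs of Laurent polynomials.
\end{defn}

To construct elements of $\cE_0$ we use the bundle $\W=\OO(1)^4\oplus\OO(-1)^4$ on $\P^1_k$. Let $N_n^+$ be the number of its Lagrangian subbundles of degree $n$ in the family of $\OO(1)^4$. Let $N_n^-$ be the number in the other family, and put $D_n=N_n^+-N_n^-$.

\begin{lemma}\label{lem:count}
We have $D_4=1$, and $D_n=0$ both for $n>4$ and for $n\ll0$.
\end{lemma}

\begin{proof}
Only the last assertion needs proof. Lagrangians of degree $2d$ in the two families correspond to isotropic line subbundles of degree $d$ in the two half-spin bundles. These are $P\oplus P^\vee$ with $P=\OO(2)\oplus\OO^3$ and $P=\OO(1)^4$. Let $v_d$ be the number of isotropic sections of $(P\oplus P^\vee)(d)$. Passing from nonzero sections to line subbundles multiplies the generating series by $(1-X)(1-qX)/(q-1)$. So it suffices to show that $v_d$ is the same for the two bundles when $d\gg0$.

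Put $e=\deg P$ and $g(X)=\sum_d(q^{h^0(P^\vee(d))}-1)X^d$. Let $p_m$ be the number of line subbundles of $P^\vee$ of degree $-m$. Then
\[
(q-1)\sum_m p_mX^m=g(X)(1-X)(1-qX).
\]
For both choices of $P$, the kernel of a surjection $P\to\OO(m)$ has all summands of degree at least $-m$. Sorting isotropic sections by their component in $P^\vee$, we obtain for $d\ge0$
\[
v_d=q^{4d+4+e}+\sum_{m\le d}p_m\,(q^{d-m+1}-1)\,q^{3d+3+e-m}.
\]
Equivalently,
\[
\sum_{d\ge0} v_dX^d=\frac{q^{4+e}+q^{3+e}(1-q^2X)\,g(q^2X)}{1-q^4X}.
\]
Thus $v_d=\alpha q^{6d}+\beta q^{4d}$ for $d\gg0$, where $\alpha=q^7+q^5$ in both cases. The value of $(1-q^{-2})g(q^{-2})$ is $q^3-q^2-q-1$ for $e=2$, and $-q^2-1$ for $e=4$. Both give $\beta=q^8-q^7-q^5$.
\end{proof}

\begin{prop}\label{prop:two}
The space $\cE/\cE_0$ has dimension at most $2$.
\end{prop}

\begin{proof}
Fix $x=y$ transcendental over $k$. Modifying $\W$ at $x$ and then undoing the modification gives a map from a quadric $Q$ of dimension $6$ to $\Sh$. Let $R^\pm$ be the classes of the two rulings of $Q$, and put
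\[
\theta_0(Z)=\deg\bigl(Z|_Q\cdot(R^+-R^-)\bigr).
\]
This form vanishes on $I$, because $R^+-R^-$ is killed by the hyperplane class.

The $\tau$-stable Lagrangians over $Q$ are those defined over $k$. By Lemma~\ref{lem:limit}(b), those of degree $n$ index the contributions to $\theta_0(A_n)$ and $\theta_0(B_n)$. Any two such Lagrangians, of any degrees, are related by an isometry $\gamma$ of the generic fibre of $\W$. This isometry is an isogeny from our family to its translate by the automorphism $\gamma(x)$ of $Q$. Moreover $\gamma(x)$ multiplies $R^+-R^-$ by $\det\gamma$. By Lemma~\ref{lem:limit}(a) and $\iota$-invariance, there are constants $c,c'$ with
\[
\theta_0(A_n)=cD_n,\qquad\theta_0(B_n)=c'D_n .
\]
By Lemma~\ref{lem:limit}(b), the contribution of $\Lambda$ to $A_n|_Q$ is supported exactly on $\P(\Lambda|_x)$. This is a proper intersection, so the contribution is a positive multiple of a ruling. Hence $c\ne0$.

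Put $\theta_1=\theta_0\circ\partial^*$. By Lemma~\ref{lem:relations}, $\theta_1(A_n)=q^3c'D_{n+1}$ and $\theta_1(B_n)=cD_{n-1}$. Lemma~\ref{lem:count} now shows that all the forms $\theta_i\circ\Kn^j$ give elements of $\cE_0$.

Assign weight $n$ to $A_n$ and to $B_{n+1}$. The forms $\theta_0\Kn^j$ and $\theta_1\Kn^j$ vanish in weights greater than $4+j$. In weight $4+j$, the first is nonzero only on $A_{4+j}$ and the second only on $B_{5+j}$. Any $\theta$ vanishes in large weight, so by subtracting a combination of these forms we can make it vanish in all weights at least $4$. By Proposition~\ref{prop:generators}, its pair of series is then determined by its values on $A_3$ and $B_4$.
\end{proof}

\begin{cor}\label{cor:poles}
The elements of $\cE$ are pairs of rational functions. Their principal parts at $u=q^{-2}$ span a space of dimension at most $1$.
\end{cor}

\begin{proof}
The operator $\Kn$ acts on $\cE$ as multiplication by $\kappa(u)=\nu(u^{-1}+q^3u)$. Its characteristic polynomial on $\cE/\cE_0$ gives a common denominator.

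All Lagrangians in $\W_0$ have degree congruent to $h^0(\W_0(-1))$ modulo $2$, and this parity is locally constant on $\Sh$. Hence $u\mapsto-u$ preserves $\cE$. It anticommutes with $\Kn$, so $\Kn$ has trace $0$ on $\cE/\cE_0$. If the principal parts spanned a space of dimension $2$, that space would be isomorphic to $\cE/\cE_0$. The trace would then be $2\kappa(q^{-2})\ne0$.
\end{proof}

\section{Verification of the conjecture}\label{sec:verify}

Extending $k$ is injective on rational Chow groups. We may therefore assume that $E$ and $E'$ have split multiplicative reduction at $\infty$.

\subsection{One-cycles on threefolds}
For a smooth projective threefold $Y$ over $k$, let $G(Y)\subset\CH^2(Y)$ be the subspace of numerically trivial classes. Smooth projective models exist by \cite{cp}. The Frobenius endomorphism $F$ of $Y$ satisfies
\begin{equation}\label{eq:frob}
F_*=q,\qquad F^*=q^2\qquad\text{on }G(Y).
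\end{equation}

\begin{lemma}\label{lem:birational}
The map $G(Y)\to G(Y')$ induced by a class in $\CH^3(Y\times Y')$ depends only on the restriction of that class to $\operatorname{Spec}(k(Y)\otimes_kk(Y'))$. In particular $G(Y)$ depends only on $k(Y)$.
\end{lemma}

\begin{proof}
A class supported over a divisor in either factor acts through numerically trivial zero-cycles or divisors on a smooth projective surface over $k$. These are torsion, by \cite{ks} and by the finiteness of the group of $k$-points of $\operatorname{Pic}^\tau$.
\end{proof}

Decompose $\CH_0(E\times E')$ under the two negations. The classes invariant under one of them come from $\P^1\times E'$ or $E\times\P^1$. Thus $T(E\times E')\otimes\Q$ is the part on which both negations act by $-1$. It is also the degree $0$ part of $\CH_0(S)$, where $S=\Km(E\times E')$. Let $W\to\P^1$ be a smooth projective threefold with generic fibre $S$.

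\begin{lemma}\label{lem:lift}
Every class of degree $0$ in $\CH_0(S)$ is the restriction of an element of $G(W)$.
\end{lemma}

\begin{proof}
Let $z$ be any extension of the class. Suppose that a divisor has degree $0$ on all vertical curves. It is then trivial on the K3 surface $S$, so by Zariski's lemma it is a rational combination of fibres. It therefore has degree $0$ on $z$. By linear duality, $z$ is numerically equivalent to a vertical $1$-cycle, which we subtract.
\end{proof}

\subsection{Pairs of Drinfeld modules}
Let $\Omega\supset k$ be algebraically closed. A \emph{$\tau$-space} is a finite-dimensional $\Omega(t)$-vector space $N$ with an isomorphism $\tw N\cong N$. The motive of the Drinfeld module $\phi_t=x+g\tau+\tau^2$ gives a $\tau$-space $N(x,g)$ of dimension $2$. Its determinant does not depend on $g$. For fixed $x$, isomorphisms between these $\tau$-spaces correspond to quasi-isogenies \cite{drinfeld74,anderson}. The determinant defines a quadratic form on
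\[
\bV(x,g,g')=\Hom(N(x,g'),N(x,g)).
\]
The motives extend this space to an orthogonal bundle $\V$ of rank $4$ on $\A^1$, and $\V\dashrightarrow\tw\V$ is a modification at $x$.

For $v\ne\infty$, the rational Tate module of $\bV$ is isometric to $V_v=(M_2(K_v),\det)$. At $\infty$ both $N(x,g)$ and $N(x,g')$ are simple of the same half-integral slope. So $\bV$ has slope $0$ there, and its rational Tate module is isometric to the quaternion division algebra $V_\infty$ with its norm form. In particular $V_\infty$ is anisotropic, and so $\bV$ has no nonzero isotropic $\tau$-stable subspace.

\begin{notation}
Let $H_v=\SO(V_v)$. For $v\neq\infty$ this is the group of pairs of matrices of equal determinant modulo scalars, so it maps to $\PGL_2(K_v)^2$. Let $s_v$ be the main involution of the algebra $V_v$; it is an isometry of determinant $-1$. Let $\bH$ be the group generated by $\prod_v'H_v$ and $s=(s_v)_v$.
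\end{notation}

Consider triples $a=(x,\bV,\eta)$. Here $\bV\cong\bV(x,g,g')$ for some algebraically independent $x,g,g'$, and $\eta$ is an isometry from $\prod'V_v$ to the adelic Tate module of $\bV$. We require $\eta$ to carry fixed orientations of the $V_v$ (the standard ones for $v\ne\infty$) to a single orientation of $\bV$. The group $\bH$ acts on triples by composition with $\eta$.

\begin{lemma}\label{lem:tower}
For a sufficiently small compact open $U\subset\bH$, the triples modulo $U$ are the geometric points of a finite product $\cK_U$ of function fields of dimension $3$ over $k$, which carries a universal family. The group $\bH$ acts on the tower of the $\cK_U$, transitively on its components. The tower dominates the square, over $K\cong k(x)$, of the tower of Drinfeld modular curves for $\PGL_2$, equivariantly for the maps $H_v\to\PGL_2(K_v)^2$.
\end{lemma}

\begin{proof}
Exchanging $g$ and $g'$ reverses the orientation, so we may take the orientation of $\bV$ to be the standard one. Then $\eta$ determines level structures, up to scalars, on the two Drinfeld modules.

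An oriented isometry between two such spaces with the same $x$ comes from a pair of linear maps $(\alpha,\alpha')$, unique up to a common scalar. Compatibility with $\tau$ means that $\tw\alpha=c\alpha$ and $\tw\alpha'=c\alpha'$ for some $c\in\Omega(t)^*$. Taking determinants shows that $c^2$ has the form $\tw d/d$. So the divisor of $c$ has sum zero on each $\tau$-orbit, and hence $c=\tw f/f$ for some $f$. After rescaling, $\alpha$ and $\alpha'$ are quasi-isogenies. This gives the map to the Drinfeld tower. Since a generic Drinfeld module has only scalar endomorphisms, it also shows that the oriented automorphisms of $\bV$ are $\pm1$.

For small $U$ there are finitely many triples modulo $U$ over each pair of $j$-invariants. They are defined over a separable extension, because the Tate modules are \'etale. They have no automorphisms when $-1\notin U$, so Galois descent gives $\cK_U$ and the universal family. Transitivity holds because all the generic $(x,g,g')$ are conjugate and $\bH$ is transitive on the choices of $\eta$.
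\end{proof}

Thus $\bG=\varinjlim_UG(\cK_U)$ is a smooth representation of $\bH$.

\subsection{Pulling back the Lagrangian cycles}
Write $-V_v$ for $V_v$ with its form negated. For a lattice $L_v\subset V_v\oplus-V_v$ and an isometry $\gamma_v$ of $V_v$, put
\[
d_{L_v}(\gamma_v)=\log_q\vol\{e\in V_v:(e,\gamma_ve)\in L_v\},
\]
where a maximal order has volume $1$. Let $L=(L_v)$ be a collection of \emph{self-dual} lattices, equal to $M_2(\OO_v)^2$ for almost all $v$, and put $d_L=\sum_vd_{L_v}$. This function on $\bH$ is bounded above, and its level sets are compact and open.

\begin{prop}\label{prop:vanishing}
For every such $L$, every $z\in\bG$ and every linear form $\xi\colon\bG\to\Q$, the Laurent series
\[
Z(u)=\int_{\bH}u^{-d_L(\gamma)}\,\xi(\gamma z)\,d\gamma
\]
is a rational function that vanishes at $u=q^{-2}$.
\end{prop}

\begin{proof}
Choose $U$ so small that it fixes $z$ and that $U\times U$ stabilizes $L$. Give $U$ volume $1$. Let $Y$ be a sufficiently small smooth model of $\cK_U$. For $(a,b)\in Y\times Y$, the lattices $L_v$ and the level structures extend $\bV_a\oplus-\bV_b$ to an orthogonal bundle $\W_0$ on $\P^1$. Its twist $\tw\W_0$ differs from it by a modification of the first summand at $x_a$ and one of the second summand at $x_b$. Performing them in this order, or in the opposite order, gives two maps $j,j'\colon Y\times Y\to\Sh$. They satisfy
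\begin{equation}\label{eq:maps}
\partial j=j'\circ(F\times1),\qquad\partial j'=j\circ(1\times F),\qquad j'=\sigma j\ \text{ where }x_a\ne x_b .
\end{equation}

By Lemma~\ref{lem:birational}, the formulas $\theta(C)=\xi((j^*C)_*z)$ and $\theta'(C)=\xi((j'^*C)_*z)$ define linear forms. They vanish on $I$, because each $h_i$ pulls back to a divisor class from one factor. Let $(\alpha,\beta)$ and $(\alpha',\beta')$ be the corresponding elements of $\cE$.

We compute them over $\operatorname{Spec}(\cK_U\otimes\cK_U)$. A $\tau$-stable Lagrangian meets neither summand, so it is the graph of an isometry $\bV_a\cong\bV_b$. The Frobenius orbit of the leg is an invariant of the $\tau$-space. Each contribution therefore lies either on the diagonal $x_a=x_b$ or on one of its Frobenius translates, and these are disjoint from the diagonal. Away from the diagonal, \eqref{eq:maps} and Lemma~\ref{lem:relations} give $j^*A_n=j'^*B_n$ and $j^*B_n=j'^*A_n$.

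On the diagonal, the Lagrangians are the graphs of elements $\gamma\in U\backslash\bH$, lying over the Hecke correspondences $b=a\gamma^{-1}$. Such a Lagrangian has degree $d_L(\gamma)+n_0$ for a constant $n_0$. In either order, the first line $\ell$ lies in a summand. For $\gamma=1$ it is therefore not contained in the graph, and by isogeny the same is true for all $\gamma$. So the first modification lowers the Lagrangian.

By Lemma~\ref{lem:limit}(b), this Lagrangian contributes nothing to $A_n$. It contributes to $B_n$, for $n=d_L(\gamma)+n_0$, with positive multiplicity, since the intersection is proper. By Lemmas~\ref{lem:limit}(a) and~\ref{lem:tower}, this multiplicity is a constant $m$ for $j$ and a constant $m'$ for $j'$. With $Z_0=u^{-n_0}Z$, we obtain
\[
\beta=\alpha'+mZ_0,\qquad\beta'=\alpha+m'Z_0 .
\]

On the other hand, $A_n=\partial^*B_{n+1}$. The correspondence $(F\times1)^*C$ acts as $C_*F_*$, and $(1\times F)^*C$ acts as $F^*C_*$. So \eqref{eq:frob} and \eqref{eq:maps} give $\alpha=qu\beta'$ and $\alpha'=q^2u\beta$. Solving these four equations,
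\[
(\alpha,\beta)=Z_0\cdot\Bigl(\frac{m'qu}{1-qu},\ \frac{m}{1-q^2u}\Bigr),\qquad
(\alpha',\beta')=Z_0\cdot\Bigl(\frac{mq^2u}{1-q^2u},\ \frac{m'}{1-qu}\Bigr).
\]
By Corollary~\ref{cor:poles}, $Z$ is rational. Suppose that it does not vanish at $q^{-2}$. Then both pairs have a pole there. Its highest order is attained only in the second coordinate of the first pair, and only in the first coordinate of the second. The two principal parts are thus independent, which contradicts Corollary~\ref{cor:poles}.
\end{proof}

\subsection{Local integrals}
Let $R\subset\Q((u))$ be the local ring of $\Q[u]$ at $u=q^{-2}$, and let $\m$ be its maximal ideal. An \emph{admissible weight} at $v$ is an $R$-linear combination of the functions $u^{-d_{L_v}}$ on $\mathrm O(V_v)$, with $L_v$ self-dual. By Proposition~\ref{prop:vanishing}, the integral defining $Z$ still lies in $\m$ if admissible weights are used at finitely many places.

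Let $\varpi$ be a uniformizer at $v$. A lattice $X$ is \emph{$\varpi$-modular} if $X^\vee=\varpi^{-1}X$.

\begin{lemma}\label{lem:weights}
\begin{enumerate}
\item[(a)] If $X\subset V_v\oplus-V_v$ is $\varpi$-modular, then $u^{-d_X}$ is admissible.
\item[(b)] There are arbitrarily small compact open neighbourhoods $N$ of $1$ in $H_v$ for which some admissible weight restricts to $\mathbf 1_N$ on $H_v$.
\item[(c)] For these $N$, the function $(1-q^2u)\mathbf 1_N$ on all of $\mathrm O(V_v)$ is admissible.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $r=q^{\deg v}$ and $y=u^{-\deg v}$, so that $y=r^2$ at $u=q^{-2}$. The self-dual lattices $L_P$ between $X$ and $X^\vee$ correspond to the Lagrangians $P$ of the split $8$-dimensional space $X^\vee/X$. Let $\bar\Lambda$ be the reduction of the graph of $\gamma$ in this space. Then
\[
u^{-d_{L_P}(\gamma)}=u^{-d_X(\gamma)}\,y^{\dim(P\cap\bar\Lambda)}.
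\]
We must therefore invert the matrix $\mathsf M=(y^{\dim(P\cap P')})_{P,P'}$, or its block $\mathsf M_0$ belonging to one family.

Let $\mathsf J$ be the all-one matrix. Let $\mathsf A$ and $\mathsf N$ be the incidence matrices for intersections of dimension $2$ and $3$. The diagonal and off-diagonal blocks of $\mathsf M$ are
\[
\mathsf M_0=\mathsf J+(y^2-1)\mathsf A+(y^4-1)\qquad\text{and}\qquad y\mathsf J+(y^3-y)\mathsf N .
\]
We have $\mathsf N\mathsf N^t=(r+1)(r^2+1+\mathsf A)$. On functions of sum zero, $\mathsf A$ has eigenvalues $r^3-1$ and $-r^2-1$ \cite[\S9.4]{bcn}. Hence $\mathsf M$ is diagonalizable over $\Q$ in a basis independent of $y$, with eigenvalues
\[
\prod_{i=0}^3(y\pm r^i),\qquad(y^2-1)(y\pm r)(y\pm r^2),\qquad(y^2-1)(y^2-r^2),
\]
where the signs agree within each expression. The eigenvalues of $\mathsf M_0$ are its row sum, $(y^2-1)(y^2+r^3)$ and $(y^2-1)(y^2-r^2)$. So the row sum of $\mathsf M$ is a unit of $R$, which proves (a). Moreover $\mathsf M_0^{-1}$ and $(1-q^2u)\mathsf M^{-1}$ have entries in $R$.

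Now choose dual lattices $L^+$ and $L^-$ in the graphs of $1$ and $-1$, and take $X=\varpi^{-i}L^+\oplus\varpi^{i+1}L^-$ with $i$ large. Let $N$ be the set of $\gamma$ whose graph has the same reduction as the graph of $1$. These sets shrink to $1$ as $i$ grows, and $d_X$ is constant on $N$. The graphs of elements of $H_v$ all reduce to one family. Applying $\mathsf M_0^{-1}$ gives (b), and applying $\mathsf M^{-1}$ gives (c).
\end{proof}

Let $\Sigma$ consist of $\infty$ and the places where $E$ or $E'$ has bad reduction. For $w\notin\Sigma$, let $a_w,a_w'$ be the traces of Frobenius. By geometric modularity \cite{drinfeld74,gr}, there are nonconstant maps $f,f'$ over $K$ from a Drinfeld modular curve $X_0(\mathfrak n)$ to $E$ and $E'$. Here $\mathfrak n$ is supported on $\Sigma$, and the Hecke operator at $w$ multiplies $f$ and $f'$ by $a_w$ and $a_w'$, up to constants.

Take a class in $T(E\times E')\otimes\Q$. Lift it by Lemma~\ref{lem:lift}, and pull it back by $f\times f'$ to $\bG$. From now on we work with its image $z$ in $\mathbf C$, the direct limit of the groups $\CH_0$ of the generic fibres over $K$ of the threefolds in our tower. The map $\bG\to\mathbf C$ is $\bH$-equivariant.

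Fix $w\notin\Sigma$. Translating $f$ and $f'$ by $\PGL_2(K_w)$ gives maps $f_p$ and $f'_{p'}$, indexed by the vertices of the Bruhat--Tits tree at $w$. These give classes $z_{p,p'}$ in the image of $\bG$, which $H_w$ permutes according to its action on pairs of vertices. By the seesaw principle, the difference between the graphs of $f$ and $-f$ is additive in $f$ modulo rational equivalence. Constant maps act as zero on our class. Therefore
\begin{equation}\label{eq:hecke}
\sum_{r\sim p}z_{r,p'}=a_wz_{p,p'},\qquad\sum_{r\sim p'}z_{p,r}=a_w'z_{p,p'},
\end{equation}
where $\sim$ denotes adjacency.

A pair of vertices also determines a lattice $M_{p,p'}\subset V_w$, consisting of the homomorphisms between the corresponding lattices of rank $2$. We scale it to be self-dual or $\varpi$-modular. Let $d_{p,p'}$ be the function $d$ attached to $M_{p,p'}\oplus M_{p,p'}$, shifted so that it vanishes at $1$. By Lemma~\ref{lem:weights}(a), $u^{-d_{p,p'}}$ is admissible.

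\begin{lemma}\label{lem:unramified}
Give the stabilizers of pairs of vertices in $H_w$ volume $1$, and put $X=u^{\deg w}$ and $q_w=q^{\deg w}$. Then
\[
\int_{H_w}u^{-d_{p,p'}(\gamma)}\,\gamma z_{p,p'}\,d\gamma=(1-X^2)(1-q_w^2X^2)\,L_w(X)\,z_{p,p'},
\]
where $L_w$ is the Euler factor of $H^1(E)\otimes H^1(E')$.
\end{lemma}

\begin{proof}
The orbit of $(p,p')$ consists of the pairs at distances $(m,m')$ from it with $m\equiv m'\pmod 2$. An element moving $(p,p')$ to such a pair has elementary divisors with exponents $\pm(m+m')/2$ and $\pm(m-m')/2$. Its weight is therefore $X^{\max(m,m')}$.

Define $c_n$ by $\sum c_nX^n=(1-a_wX+q_wX^2)^{-1}$, and define $c_n'$ similarly. By \eqref{eq:hecke}, summing over the vertices at distances $n,n-2,\dots$ in the first tree multiplies $z_{p,p'}$ by $c_n$. So the integral is $(1-X^2)\sum_nc_nc_n'X^n\,z_{p,p'}$. Rankin's identity $\sum c_nc_n'X^n=(1-q_w^2X^2)L_w(X)$ completes the proof.
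\end{proof}

The product of these factors over all $w\notin\Sigma$ is
\[
\Phi(u)=\frac{L^\Sigma(H^1(E)\otimes H^1(E'),u)}{\zeta^\Sigma(u^2)\,\zeta^\Sigma(q^2u^2)},
\]
where $\zeta^\Sigma$ is the zeta function of $\P^1\setminus\Sigma$. The denominator is a unit of $R$. The numerator is rational by Grothendieck's trace formula, and its reciprocal zeros have absolute value at most $q^{3/2}$ by \cite{deligne}. Thus
\begin{equation}\label{eq:nonzero}
\Phi\notin\m .
\end{equation}
If $a_w=a_w'$ for all $w\notin\Sigma$, the numerator is the $L$-function of $H^1(E)^{\otimes2}$, which contains $\Q_\ell(-1)$ as a summand. In that case $\Phi$ has a pole at $q^{-2}$.

\subsection{Proof of Theorem~\ref{thm:main}}
Suppose that our class in $T(E\times E')\otimes\Q$ is nonzero. Pullback by a generically finite map is injective, so $z\ne0$. Choose a linear form $\xi$ on $\mathbf C$ with $\xi(z)=1$. At each $v\in\Sigma$, take a weight as in Lemma~\ref{lem:weights}(b), with $N$ so small that it fixes $z$ and all the $z_{p,p'}$. Give $N$ volume $1$.

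First suppose that $a_w=a_w'$ for all $w\notin\Sigma$. At $\infty$, use the weight of Lemma~\ref{lem:weights}(c) instead. It vanishes on the coset of $s$. With the standard lattices outside $\Sigma$, Proposition~\ref{prop:vanishing} and Lemma~\ref{lem:unramified} give $(1-q^2u)\Phi\in\m$. This is impossible, since $\Phi$ has a pole at $q^{-2}$.

Now suppose that $a_w\ne a_w'$ for some $w\notin\Sigma$. Apply Proposition~\ref{prop:vanishing} to $z_{p,p'}$, using the weight $u^{-d_{p,p'}}$ at $w$. The integral over $\prod'H_v$ is $\Phi\cdot\xi(z_{p,p'})$.

To compute the integral over the other coset, choose $h\in H_w$ taking $(p,p')$ to $(p',p)$. Then $s_wh$ stabilizes $M_{p,p'}$. We write the coset at $w$ as $s_whH_w$ and integrate first over the places outside $\Sigma$. The result is $\Phi\cdot J(z_{p',p})$. Here $J$ is the linear map with values in $\Q((u))$ given by applying $(s_v)_{v\notin\Sigma}$, integrating over $\prod_{v\in\Sigma}s_vH_v$ against our weights, and applying $\xi$. It does not depend on $p$ or $p'$. Thus
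\[
\Phi\cdot\bigl(\xi(z_{p,p'})+J(z_{p',p})\bigr)\in\m\qquad\text{for all }p,p'.
\]

Let $p'$ be the standard vertex. Taking $p=p'$, and then summing over the neighbours $p$ of $p'$ by means of \eqref{eq:hecke}, we find
\[
\Phi\cdot(1+J(z))\in\m,\qquad\Phi\cdot(a_w+a_w'J(z))\in\m .
\]
Hence $(a_w-a_w')\Phi\in\m$, contrary to \eqref{eq:nonzero}. This proves that $T(E\times E')\otimes\Q=0$. \qed

\section{Examples}\label{sec:examples}

\subsection{Squares}
We prove Corollary~\ref{cor:square}. A non-isotrivial curve $E$ has a quadratic twist with multiplicative reduction at a pole of $j(E)$. Twisting both factors by the same character does not change the Kummer surface, so Theorem~\ref{thm:main} applies. Over $\overline\F_p(t)$, the curve and any given zero-cycle descend to some $\F_q(t)$.

\subsection{Fields of higher genus}
\begin{cor}
Let $E,E'$ be elliptic curves over $K$ with multiplicative reduction at $v$. Let $K'$ be a compositum of quadratic extensions of $K$ that are unramified at $v$. Then $T((E\times E')_{K'})$ is torsion.
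\end{cor}

\begin{proof}
We may assume that $K'/K$ is finite. Negation on $E'$ acts by $-1$ on the rational Albanese kernel. So for each character $\psi$ of the Galois group, the $\psi$-eigenspace is $T(E\times E'^{\psi})\otimes\Q$, where $E'^\psi$ is the quadratic twist. This twist is still multiplicative at $v$.
\end{proof}

\begin{example}
Let $g,g'\in\F_q[t]$ be nonzero polynomials of any degrees with $g(0)=g'(0)=0$. The curves
\[
E\colon y^2=x^3+x^2+g(t),\qquad E'\colon y^2=x^3+x^2+g'(t)
\]
are multiplicative at $t=0$. Hence Conjecture~\ref{conj:bb} holds for $E\times E'$ over every field $K'=\F_q(t,\sqrt{d(t)})$ with $d\in\F_q[t]$ and $d(0)\ne0$. In particular, for all $P\in E(K')$ and $P'\in E'(K')$, some positive multiple of
\[
[(P,P')]-[(P,0)]-[(0,P')]+[(0,0)]
\]
is rationally equivalent to zero.
\end{example}

\end{document}
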